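\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\del}{\partial}
\newcommand{\n}{\mathbf n}
\newcommand{\bc}{\mathbf c}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\xist}{\overline\xi_{\rm st}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Def}{Def}

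\begin{document}

\title{On the space of symplectic fillings of a lens space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to symplectomorphism the completed symplectic fillings of a lens space with its standard contact structure, assuming neither exactness nor minimality. We also determine the weak homotopy type of the compactly supported symplectomorphism group of each filling. For a minimal filling the symplectic mapping class group is a product of braid groups. The space of exact fillings turns out to be weakly equivalent to the complement of the discriminant in the versal deformation of the associated cyclic quotient singularity. The method also covers a family of virtually overtwisted structures, including all those on $L(p,1)$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{s:intro}

Fix coprime integers $p>q\geq1$, and let $V$ be the quotient of $\C^2$ by the group of matrices $\mathrm{diag}(\ze,\ze^q)$ with $\ze^p=1$. With the standard form $\om_0$, the manifold $V\setminus\{0\}$ is the symplectization of the standard contact structure $\xist$ on the lens space $L(p,q)$. Set $V_R=\{|z|>R\}\subset V$.

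A \emph{complete filling} of $(L(p,q),\xist)$ is a connected symplectic four--manifold $(W,\om)$ with a symplectic embedding of some $V_R$ such that $W\setminus V_{R'}$ is compact for all $R'\geq R$. An \emph{isomorphism} of complete fillings is a symplectomorphism which is the identity on $V_{R'}$ for large $R'$. The automorphism group of $W$ is thus its group $\Symp_c(W)$ of compactly supported symplectomorphisms. Every strong or weak filling becomes a complete one when a suitable open collar is attached (\cite{El}, see \cite[\S3]{Li}).

Lisca~\cite{Li} classified the fillings of $(L(p,q),\xist)$ up to diffeomorphism, extending work of Eliashberg and McDuff~\cite{McD}. Bhupal and Ono~\cite{BO} studied them up to symplectic deformation. N\'emethi and Popescu--Pampu~\cite{NP} proved Lisca's conjecture that the minimal ones are the Milnor fibers of $V$. Etnyre and Roy~\cite{ER}, and Christian and Li~\cite{CL}, extended the diffeomorphism classification to all tight structures.

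The group $\Symp_c(W)$ has been computed for particular fillings: $T^*S^2$ by Seidel~\cite{Se}, $T^*\mathbb{RP}^2$ by Evans~\cite{Ev}, the $A_n$ Milnor fibers by Evans~\cite{Ev} and Wu~\cite{Wu}, the line bundles $\OO(-p)$ with symplectic zero section by Coffey~\cite{Co}, and the rational homology balls by Adaloglou, Bargall\'o i G\'omez and Hauber~\cite{ABH}. For the Milnor fibers of $T$--singularities, Buck~\cite{Bu} classified the Lagrangian spheres and gave evidence for a set of generators of $\pi_0\Symp_c$.

Here we classify all complete fillings up to isomorphism and compute $\Symp_c$ for each of them. We first recall Lisca's notation. Write
\[
\frac p{p-q}=[b_1,\ldots,b_k]=b_1-\frac1{[b_2,\ldots,b_k]},\qquad b_i\geq2.
\]
A \emph{strict blowup} of a tuple of integers inserts a $1$ to the right of some entry and adds $1$ to its neighbors. Let $\bZ_{p,q}$ be the set of tuples $\n=(n_1,\ldots,n_k)$ obtained from $(0)$ by strict blowups and satisfying $n_i\leq b_i$. Surgery on a chain of unknots with framings $n_i$ gives $S^1\times S^2$. The manifold $W_{p,q}(\n)$ is obtained from $S^1\times D^3$ by attaching $b_i-n_i$ two--handles along $(-1)$--framed meridians of the $i$--th unknot, for each $i$. Lisca proved that the fillings are, up to diffeomorphism, the blowups of these manifolds.

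Let $P_i$ be the set of two--handles attached at the $i$--th unknot, let $P=\bigsqcup P_i$, and let $\fS$ be the product of the symmetric groups of the $P_i$. Define positive integers $m_1,\ldots,m_k$ by
\begin{equation}\label{e:mult}
m_0=0,\quad m_1=1,\quad m_{i+1}=n_im_i-m_{i-1}.
\end{equation}
We call $i$ \emph{outer} if $m_i=1$ and \emph{inner} otherwise; $1$ and $k$ are outer. A handle $\al\in P_i$ runs $m_\al:=m_i$ times over the one--handle, so
\[
H^2(W_{p,q}(\n);\R)\cong\R^P/\R\,(m_\al)_{\al\in P}.
\]
We write a class as a vector of \emph{weights} $w=(w_\al)$, with the sign convention of Section~\ref{s:complex}.

\smallskip
{\bf Definition.} Let $\UU_0$ be the space with one coordinate $t_\al$ for each $\al\in P$ and one coordinate $v_i\in\C$ for each outer $i<k$. For $\al\in P_i$ we take $t_\al\in\C$ if $i$ is outer and $t_\al\in\C^*$ if $i$ is inner. Define subspaces $\Delta_{\al\be}\subset\UU_0$ for two kinds of pairs.
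\begin{enumerate}
\item[(A)] If $\al\neq\be$ lie in the same $P_i$, then $\Delta_{\al\be}=\{t_\al=t_\be\}$.
\item[(B)] If $\al\in P_i$ and $\be\in P_{i'}$ with $i<i'$ both outer, then
\[
\Delta_{\al\be}=\{t_\al=v_i,\quad v_l=0\text{ for all outer $l$ with }i<l<i',\quad t_\be=0\}.
\]
\end{enumerate}
Remove from $\UU_0$ the subspaces of kind (A) with $w_\al=w_\be$ and those of kind (B) with $w_\al\leq w_\be$. The stabilizer $\fS_w$ of $w$ acts freely on what is left, and $\MM(\n,w)$ is the quotient.

\begin{theorem}\label{t:main}
Let $p>q\geq1$ be coprime integers.
\begin{enumerate}
\item The isomorphism classes of complete fillings of $(L(p,q),\xist)$ correspond bijectively to the triples consisting of
\begin{itemize}
\item a tuple $\n\in\bZ_{p,q}$,
\item an arbitrary class $w\in H^2(W_{p,q}(\n);\R)$, taken modulo $\fS$,
\item a sequence $\bc=(c_1\geq\cdots\geq c_r>0)$, with $r\geq0$.
\end{itemize}
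The filling $W(\n,w,\bc)$ is diffeomorphic to the interior of $W_{p,q}(\n)\# r\overline{\CP}^2$. Its symplectic class is $w$ on the first summand and takes the values $c_1,\ldots,c_r$ on the exceptional classes.
\item For the minimal fillings $W(\n,w)$, those with $r=0$, there is a weak homotopy equivalence
\[
B\Symp_c(W(\n,w))\simeq\MM(\n,w).
\]
\item For every $r$, the space $B\Symp_c(W(\n,w,\bc))$ is weakly equivalent to the finite--dimensional manifold $\MM(\n,w,\bc)$ of Definition~\ref{d:model}.
\end{enumerate}
\end{theorem}

A \emph{block} is a maximal subset of some $P_i$ on which $w$ is constant.

\begin{cor}\label{c:main}
Let $W=W(\n,w)$ be a minimal complete filling.
\begin{enumerate}
\item[(a)] The group $\pi_0\Symp_c(W)$ is a product with one factor for each block $Q\subset P_i$. The factor is the braid group on $|Q|$ strands of the plane if $i$ is outer, and of the annulus if $i$ is inner.
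\item[(b)] The identity component of $\Symp_c(W)$ is weakly contractible if and only if $w_\al>w_\be$ for every pair of kind {\rm(B)}.
\item[(c)] Let $p\geq3$, $q=1$ and $\n=(1,2,\ldots,2,1)$, so that $W$ is a plane bundle over $S^2$. Let $\gamma$ be the generator of $H_2(W;\Z)$ with $c_1(\gamma)=2-p$. Then $\Symp_c(W)$ is weakly contractible if $\om(\gamma)>0$, and weakly equivalent to $\Omega S^{2p-3}$ if $\om(\gamma)\leq0$.
\end{enumerate}
\end{cor}

For instance, for the $T$--singularity $\frac1{du^2}(1,duv-1)$ with $u\geq2$, the Milnor fiber considered in~\cite{Bu} has $d$ two--handles, all at one inner index (cf.~\cite{St}). Its group $\Symp_c$ is therefore weakly equivalent to the annular braid group on $d$ strands.

The exact fillings are the $W(\n,0)$. Let $\Def^\circ(V)$ be the set of points with smooth fiber in the base of the miniversal deformation of $V$. Lisca's conjecture matches the components of $\Def^\circ(V)$ with fillings. In fact the two homotopy types agree.

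\begin{theorem}\label{t:versal}
There is a weak homotopy equivalence
\[
\bigsqcup_{\n\in\bZ_{p,q}}B\Symp_c(W(\n,0))\simeq\Def^\circ(V).
\]
\end{theorem}

Now write $p/q=[a_1,\ldots,a_h]$ with $a_l\geq2$. Every tight structure on $L(p,q)$ is Legendrian surgery on a chain of $h$ unknots, the $l$--th stabilized $a_l-2$ times~\cite{Gi,Ho}. There are $k-1$ stabilizations in all, and we list them along the chain. For $1<j<k$, let $\xi_j$ be the structure for which the first $j-1$ are positive and the rest are negative. Complete fillings of $\xi_j$ are defined using its symplectization.

\begin{theorem}\label{t:vot}
Theorem~\ref{t:main} holds for $(L(p,q),\xi_j)$, with $\bZ_{p,q}$ replaced by $\{\n\in\bZ_{p,q}\mid m_j=1\}$ and with $\MM$ modified as in Section~\ref{s:vot}. In particular, $\Symp_c(W)$ is weakly contractible for every minimal complete filling $W$ of a virtually overtwisted structure on $L(p,1)$.
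\end{theorem}

Tight structures which require two or more changes of sign are not covered by our method.

The main step is to show that, on a compactified filling, any compact family of tame almost complex structures can be deformed to a family of integrable ones. Abreu, Granja and Kitchloo~\cite{AGK} proved a comparison of this kind for rational ruled surfaces, by matching stratifications. We construct the deformation directly. The compactification by a chain of spheres, and the homological analysis of that chain, follow~\cite{Li}. Fibered almost complex structures are used in a similar way by Siebert and Tian~\cite{ST}. The subspaces of kind (B) reflect the ``jumping feathers'' of affine geometry~\cite{FKZ}.

Section~\ref{s:cor} derives Corollary~\ref{c:main} from Theorem~\ref{t:main}. Section~\ref{s:compact} passes from fillings to closed almost complex manifolds, Section~\ref{s:integrable} makes these integrable, and Section~\ref{s:complex} describes the resulting complex surfaces. Theorems~\ref{t:main} and~\ref{t:versal} are proved in Section~\ref{s:proofs}, and Theorem~\ref{t:vot} in Section~\ref{s:vot}.

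\section{The proof of Corollary~\ref{c:main}}\label{s:cor}

Define $\MM'$ like $\MM(\n,w)$, but remove only the subspaces of kind (A). It is the product of a vector space with one unordered configuration space of $\C$ or $\C^*$ for each block. So $\MM'$ is aspherical, and its fundamental group is the one in (a). We have $\MM(\n,w)=\MM'\setminus Z$, where $Z$ is a closed analytic set of complex codimension at least two. Removing $Z$ does not change $\pi_1$, which gives (a).

The set $Z$ is empty exactly under the condition in (b), and then $\MM(\n,w)$ is aspherical. Suppose $Z$ has a component of codimension $e$. The universal cover of $\MM(\n,w)$ is the complement of the preimage $\widetilde Z$ in the contractible universal cover of $\MM'$. A small sphere $S^{2e-1}$ around a general point of a lift of that component has linking number one with the lift. It is therefore nonzero in homology, and $\MM(\n,w)$ is not aspherical. This gives (b).

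In (c) we have $k=p-1$, all indices are outer, and $P=\{\al,\be\}$ with $\al\in P_1$, $\be\in P_k$. Thus $\UU_0=\C^p$, and $\Delta_{\al\be}$ is a line, whose complement is homotopy equivalent to $S^{2p-3}$. The class $\gamma$ is the class $\gamma_{\al\be}$ of~\eqref{e:gamma} below, so $\om(\gamma)=w_\al-w_\be$. \qed

\section{Compactifications of complete fillings}\label{s:compact}

We work with smooth families. Objects which can be pulled back and glued in families have a classifying space, whose homotopy groups are described by deformation classes of families (see \cite[\S2.4]{MW}). By the usual compression criterion, a map of such spaces is a weak equivalence if the following holds for discs $T$ of all dimensions $\geq0$:
\begin{itemize}
\item[$(*)$] given a family of the target type over $T$ and a lift of it near $\del T$, the family can be deformed, keeping it fixed near $\del T$, so that the lift extends over $T$.
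\end{itemize}

In a family of complete fillings we require that $[\om]$ be locally constant, and that the ends be identified with $V_R$ for a locally uniform $R$. The lens space has no real cohomology in degrees one and two, so $H^2_c(W;\R)=H^2(W;\R)$. By Moser's argument such a family is locally trivial. Hence the classifying space of complete fillings is
\begin{equation}\label{e:F}
\mathcal F\simeq\bigsqcup_{[W]}B\Symp_c(W).
\end{equation}

The surface $V$ is toric, with lattice $\Z^2+\Z\frac1p(1,q)$ and with the positive quadrant as its cone. Set
\[
u_0=(0,-1),\qquad u_1=\tfrac1p(1,q-p),\qquad u_{i+1}=b_iu_i-u_{i-1},
\]
so that $u_{k+1}=pu_1-(p-q)u_0=(1,0)$. Adding the rays $-u_1,u_0,u_1,\ldots,u_k$ gives a compactification $\overline V=V\cup D$. It is smooth along the chain of spheres
\begin{equation}\label{e:D}
D=F\cup S\cup C_1\cup\cdots\cup C_k,\qquad F^2=S^2=0,\quad C_i^2=-b_i .
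\end{equation}
Let $A$ be a divisor supported on $D$ with positive coefficients which decrease rapidly from $S$ to $C_k$. It has positive degree on each component of $D$ and on the two axes of $V$, so it is ample. Choose a metric on $\OO(A)$ with positive curvature, and let $\psi=-\log\|s_A\|^2$, where $s_A$ is the canonical section. Then $\psi\to\infty$ along $D$, and $dd^c\psi$ extends across $D$ as a K\"ahler form.

\begin{defi}\label{d:pair}
A \emph{framed pair} consists of:
\begin{itemize}
\item a closed connected almost complex four--manifold $(X,J)$;
\item a chain $D$ of transverse embedded $J$--spheres as in~\eqref{e:D}, such that $J$ is integrable near the nodes of $D$;
\item a \emph{frame}, that is, nonzero vectors tangent to $S$ and to $C_1$ at $S\cap C_1$;
\item a class $\eta\in H^2(X\setminus D;\R)$ which is the restriction of the class of some symplectic form taming $J$.
\end{itemize}
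In families, $\eta$ is locally constant and ``near'' refers to the total space. The pair is \emph{complex} if $J$ is integrable. A \emph{standard} pair is one with an identification of the germ of $(X,J)$ along $D$, including the frame, with that of $\overline V$.
\end{defi}

Taming is an open condition on $J$ in the $C^0$ topology, and a convex condition on the form. So taming forms can be chosen smoothly in families, and they still tame after a $C^0$--small change of $J$.

\begin{theorem}\label{t:compact}
The space $\mathcal F$ is weakly equivalent to the space of framed pairs. Under this equivalence $W$ is diffeomorphic to $X\setminus D$ and $[\om]=\eta$.
\end{theorem}

This follows at once from the next two lemmas.

\begin{lem}\label{l:taming}
The space $\mathcal F$ is weakly equivalent to the space of standard pairs.
\end{lem}

\begin{proof}
Consider complete fillings with an $\om$--tame $J$ which is standard on some $V_R$. Forgetting $J$ is a weak equivalence. We can instead forget $\om$, keep $\eta=[\om]$, and add $D$ at infinity to get a closed manifold $X$. The forgotten forms make up a convex set. So it suffices to show that, for $J$ standard on $V_R$, the following are equivalent:
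\begin{enumerate}
\item[(i)] $J$ is tamed on $W$ by a closed form of class $\eta$ equal to $\om_0$ near infinity;
\item[(ii)] $J$ is tamed on $X$ by a closed form whose class restricts to $\eta$.
\end{enumerate}
Let $\phi$ be either $\psi$ or $\varphi=\log|z|^2$, and normalize $d^c$ so that $\om_0=dd^ce^\varphi$. In both cases $dd^c\phi\geq0$ and $dd^c\phi+d\phi\wedge d^c\phi>0$. Choose $t_0$ with $\{\phi\geq t_0\}\subset V_R$. Let $\theta$ be a closed taming form on $W$ of class $\eta$, and write $\theta=d\lambda$ on $V_R$. Replace $\theta$ there by
\[
d(\chi(\phi)\lambda)+dd^ch(\phi).
\]
Here $\chi=1$ up to $t_0+1$ and $\chi=0$ from $t_0+2$ on. The function $h$ is convex, vanishes up to $t_0$, and has $h'$ and $h''$ very large on $[t_0+1,t_0+2]$. The new form has class $\eta$ and tames $J$ where $\phi\leq t_0+2$. For $\phi=\psi$, take $h$ eventually linear; this gives (ii). For $\phi=\varphi$, take $h''>0$ beyond $t_0+1$ and $h(t)=e^t+\text{const}$ eventually; this gives (i).
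\end{proof}

\begin{lem}\label{l:cap}
The map from standard pairs to framed pairs is a weak equivalence.
\end{lem}

\begin{proof}
Take a family of framed pairs over $T$ which is standard near $\del T$. Mark a smooth point of $D$ on each of its two end components. Choose a holomorphic structure on the normal bundle of each component, equal to the usual one near the nodes. Both choices extend the toric ones near $\del T$. Each component now has two special points, nodes or marked points.

A sphere with two special points and a holomorphic line bundle is determined up to isomorphism by the degree of the bundle. An isomorphism is uniquely specified by its action on the tangent line and on the fiber at one special point, and this action is arbitrary. At a node, the normal line of one branch is the tangent line of the other. Start from the frame and move along the chain. We obtain unique isomorphisms of the components and their normal bundles with those of $\overline V$ which agree at the nodes.

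We claim that these are induced by a family of maps $\Phi$ from neighborhoods of $D$ to $\overline V$ which are holomorphic near the nodes and have complex linear differential along $D$. Away from the nodes, such maps are given locally by tubular neighborhoods. At a node, take holomorphic coordinates on source and target with the branches as axes, and put $\Phi=(xf,yg)$. The isomorphisms prescribe $f$ on the two axes, holomorphically and compatibly at the origin. So we may take $f=f(x,0)+f(0,y)-f(0,0)$, and likewise for $g$. Near $\del T$ use the given identification.

Patch these maps by the center of mass for a metric on $\overline V$ which is Euclidean in the chosen coordinates near the nodes. Use a partition of unity which near the nodes depends only on the parameter. Along $D$ the differential of the result is a convex combination of the local differentials. So $\Phi$ has the required properties and is a diffeomorphism near $D$.

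The structure $J$ and the pullback by $\Phi$ of the standard structure agree along $D$, near the nodes and near $\del T$. Interpolating between them in a thin neighborhood of $D$ is a $C^0$--small deformation of framed pairs. This proves $(*)$.
\end{proof}

\section{Deformations to integrable structures}\label{s:integrable}

This section is devoted to the following result.

\begin{theorem}\label{t:integrable}
The inclusion of complex pairs into framed pairs is a weak equivalence.
\end{theorem}

We shall use positivity of intersections, the adjunction inequality, and automatic transversality for embedded spheres of square $\geq-1$ (see \cite{HLS,We}). None of these needs a taming form. We also use that holomorphic coordinates of an integrable structure can be chosen to depend smoothly on parameters~\cite{NW}. Total spaces of families over $T$ are denoted by script letters.

We begin with a normal form. Suppose that an open set is fibered over a Riemann surface by $J$--holomorphic curves, and that $J$ induces the orientation of the base on their normal bundles. Let $z$ be a holomorphic coordinate on the base, and let $\ze$ be a smooth function which is a holomorphic coordinate on each fiber. Then
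\begin{equation}\label{e:normal}
T^{0,1}=\langle\,\del_{\bar\ze},\ \del_{\bar z}+\mu\,\del_z+\kappa\,\del_\ze\,\rangle,\qquad|\mu|<1,
\end{equation}
and every such pair of functions $(\mu,\kappa)$ defines a structure with the same complex fibers. Taking the bracket shows that $J$ is integrable if and only if $\mu$ and $\kappa$ are holomorphic in $\ze$. A change of coordinates $z'=z'(z)$, $\ze'=g(z,\ze)$ replaces $(\mu,\kappa)$ by
\[
(\mu z'_z,\ g_{\bar z}+\mu g_z+\kappa g_\ze)/\overline{z'_z}.
\]
This rule is affine, so convex combinations of such structures are well defined. Moreover, \emph{a convex combination of integrable structures, with coefficients constant along the fibers, is integrable}.

\begin{lem}\label{l:straighten}
Let $\XX$ be a family of almost complex four--manifolds over $T$, and $\EE\subset\XX$ a family of embedded $J$--spheres. Let $K\subset\XX$ be a compact set near which $J$ is integrable. Then $J$ can be deformed to a structure which is integrable near $\EE\cup K$, keeping it fixed along $\EE$ and on a fixed neighborhood of $K$. The deformation can be taken arbitrarily $C^0$--small and supported arbitrarily close to $\EE$.
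\end{lem}

\begin{proof}
Let $\nu$ be a complex normal bundle of $\EE$. There is a tubular neighborhood, parametrized by a disc bundle in $\nu$, whose fibers are $J$--holomorphically parametrized discs (\cite{NW}, \cite[\S5]{Ta}). The discs come from the contraction principle, so they depend smoothly on all parameters. A holomorphic structure on $\nu$ gives an integrable structure $J^{\rm lin}$ on the tube. It has the same complex discs as $J$ and agrees with $J$ along $\EE$.

Let $\chi\colon\EE\to[0,1]$ equal $1$ near $K\cap\EE$, with support in the open set where $J$ is integrable. Shrink the tube so that $J$ is integrable along the discs over $\operatorname{supp}\chi$, and so that the closure of the union of the discs over $\{\chi\neq1\}$ misses $K$. Then
\[
I=\chi J+(1-\chi)J^{\rm lin}
\]
is integrable, and it equals $J$ along $\EE$ and near $K$. Interpolate from $J$ to $I$ using a cutoff in $|\ze|$ at a small radius $\delta$. Since $I-J=O(|\ze|)$, the change is $O(\delta)$.
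\end{proof}

We refer to this operation as \emph{straightening} along $\EE$.

\begin{lem}\label{l:blowdown}
Suppose that the spheres of $\EE$ have square $-1$ and that $J$ is integrable near $\EE$. Then $\XX$ is the fiberwise blowup of a smooth family of almost complex manifolds along a section near which the structure is integrable.
\end{lem}

\begin{proof}
In a tube as above, $\mu$ and $\kappa$ are holomorphic in $\ze$ and vanish at $\ze=0$. The linear term of $\kappa$ makes $\nu$ a holomorphic line bundle $\OO(-1)$. Consider a formal series $f=\sum_{n\geq1}f_n\ze^n$, where $f_n$ is a smooth section of $\nu^{-n}$. The equation $(\del_{\bar z}+\mu\del_z+\kappa\del_\ze)f=0$ expresses $\bar\del f_n$ in terms of $f_1,\ldots,f_{n-1}$. Since $H^1(\OO(n))=0$, it can be solved smoothly over $T$ with any holomorphic $f_1$.

Start from a basis $f_1,g_1$ of $H^0(\OO(1))$ and apply Borel's lemma. We get smooth functions $f,g$, divisible by $\ze$, with $\bar\del_Jf$ and $\bar\del_Jg$ vanishing to infinite order along $\EE$. The map $(f,g)$ lifts to a diffeomorphism onto a neighborhood of the exceptional curve in the blowup of $\C^2$. It takes $J$ to a structure which is standard to infinite order along that curve. Such a structure descends to a smooth one near $0\in\C^2$. Its Nijenhuis tensor vanishes away from $0$, hence everywhere. Finally, repeat the lifting with holomorphic coordinates of the descended structure in place of $(f,g)$. This identifies $\XX$ with the holomorphic blowup.
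\end{proof}

Now let $(X,J,D)$ be a framed pair. By McDuff's theorem~\cite{McD}, $X$ is a symplectic blowup of a sphere bundle with fiber $F$. The base is a sphere, because $S\cdot F=1$. Each singular fiber consists of two exceptional spheres, and one of them is orthogonal to $S$. Therefore $\Lambda=\{F,S\}^\perp\subset H_2(X;\Z)$ has an orthogonal basis $e_1,\ldots,e_N$ of exceptional classes. These are all the classes of $\Lambda$ with $e^2=-1$ and $c_1(e)=1$, so they are locally constant in families.

By Gromov compactness, each $e_i$ is represented by a connected union of rational $J$--curves, and so is $F$, through any given point (see \cite{McD,We}). By positivity of intersections with $F$ and then with $S$, all components of a representative of $e_i$ lie in $\Lambda$. A representative of $F$ has one component meeting $S$, of multiplicity one, and its other components lie in $\Lambda$.

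Call an ordering of the $e_i$ \emph{good} if every irreducible $J$--curve with class in $\Lambda$ has class
\begin{equation}\label{e:leading}
e_i-\sum_{l\in I}e_l,\qquad I\subset\{i+1,\ldots,N\}.
\end{equation}
We call $i$ the \emph{leading index} of the curve.

\begin{lem}\label{l:order}
There is a good ordering which depends only on $\eta$ and on the homology classes of the components of $D$.
\end{lem}

\begin{proof}
Fix an extension $\tilde\eta$ of $\eta$ to $X$, and let $\ell(Z)=(A\cdot Z,\tilde\eta(Z))\in\R^2$, ordered lexicographically. An irreducible $J$--curve $Z$ has $A\cdot Z>0$ unless it is disjoint from $D$, and in that case $A\cdot Z=0$ and $\eta(Z)>0$. So $\ell(Z)>0$, and hence $\ell(e_i)>0$. Order the classes so that $\ell(e_1)\geq\cdots\geq\ell(e_N)$. If $Z=\sum a_le_l$, adjunction gives $\sum a_l(a_l+1)\leq2$. Since $\ell(Z)>0$, some $a_i$ is positive. Then $a_i=1$ and all other coefficients are $0$ or $-1$. If $a_l=-1$, then $\ell(e_i)>\ell(e_l)$, so $l>i$.
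\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:integrable}]
Let $\XX$ be a family of framed pairs over $T$ which is complex near a closed collar of $\del T$. Choose taming forms $\Omega$ and a constant good ordering. The deformations in Steps 1--3 are small enough to be tamed by $\Omega$.

\emph{Step 1: integrability near $D$.} Straighten along the components of $D$ in turn. Each time, let $K$ consist of the part of $\XX$ over the collar, a closed neighborhood of the nodes, and the components already treated. The other components meet a thin tube only inside $K$, so they remain holomorphic. Let $K_N$ be the union of $\mathcal D$ and the part of $\XX$ over the collar. Now $J$ is integrable near $K_N$, and it will not be changed there before Step 4.

\emph{Step 2: blowing down.} We construct blowdowns $\XX=\XX_N\to\cdots\to\XX_0$, where $\XX_i\to\XX_{i-1}$ contracts a family of spheres of class $e_i$. Suppose that $\XX_i$ has been constructed. Let $K_i\subset\XX_i$ be the union of the image of $K_N$ and the images of the centers of blowup. Then $J$ is integrable near $K_i$.

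A curve in $X$ with leading index $l>i$ has intersection $-1$ with $e_l$. It is therefore a component of the total transform of the $l$--th exceptional sphere, and it is contracted in $X_i$. By~\eqref{e:leading}, a representative of $e_i$ has exactly one component with leading index $i$, and the others have larger leading index. The image of that component is a rational curve of class $e_i$ in $X_i$. It is embedded by adjunction, and unique by positivity of intersections. By automatic transversality these spheres form a smooth family.

Straighten along this family, relative to $K_i$. The deformation is supported away from the centers, so it lifts to a small deformation on $\XX$. Lemma~\ref{l:blowdown} then gives $\XX_{i-1}$.

\emph{Step 3: the ruling.} All curves with class in $\Lambda$ are contracted in $X_0$. So each point of $X_0$ lies on an irreducible rational curve of class $F$. This curve is embedded and unique. By automatic transversality these curves are the fibers of a smooth sphere bundle $\pi\colon\XX_0\to\mathcal S$, where $\mathcal S$ is the family of sections $S$.

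The $N$ centers give $N$ sections of $\XX_0\to T$. For each of them in turn, straighten along the fibers of the current ruling through it, relative to $K_0$ and to the fibers already treated. The ruling changes, but the treated fibers persist. Let $\Sigma\subset\mathcal S$ be the compact set of points whose fiber contains a center, or is $F$, or lies over the collar. Then $J$ is integrable on $\pi^{-1}(U)$ for some open $U\supset\Sigma$.

\emph{Step 4: the remaining fibers.} Apply the normal form~\eqref{e:normal} to $\pi$, with $\ze$ identifying each fiber with $\CP^1$ and vanishing on $S$. Since $S$ is holomorphic, $\mu=\kappa=0$ along it. Locally over $\mathcal S$, the choice $\mu=\kappa=0$ is an integrable structure with the same complex fibers, for which $S$ is holomorphic. Patch these structures with $J|_{\pi^{-1}(U)}$ by a partition of unity on $\mathcal S$. The result is an integrable structure $I$, equal to $J$ over an open neighborhood $U'$ of $\Sigma$. The path
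\[
J_t=(1-t)J+tI
\]
is constant over $U'$, so it lifts to $\XX$. It keeps $D$ holomorphic and is constant near the nodes and over the collar.

It remains to tame $J_t$, which we do by Thurston's trick. Let $\sigma$ be a family of area forms on $S$ of total area one. Then $\pi^*\sigma(v,J_tv)\geq0$, with equality only when $d\pi(v)=0$. Over $U'$ the form $\Omega$ tames $J_t=J$. Over the compact complement of $U'$ the map $\pi$ is a submersion, and $\Omega$ is positive on its fibers. Hence $\Omega+R\,\pi^*\sigma$ tames every $J_t$ when $R$ is large. The class of $\pi^*\sigma$ is dual to $F\subset D$, so it vanishes on $X\setminus D$. Thus $J_t$ is a deformation of framed pairs with the same $\eta$, and $(*)$ holds.
\end{proof}

\section{Complex pairs}\label{s:complex}

Let $(X,D)$ be a complex pair. Step 2 above needs no straightening now, and it works for any good ordering. It presents $X$ as an iterated blowup of a ruled surface $X_0$ with a section of square zero, so $X_0=\CP^1\times\CP^1$. The chain $C_1\cup\cdots\cup C_k$ lies in one fiber. Since $C_1$ meets $S$, it is the proper transform of a fiber of $X_0$. Choose coordinates on $X_0$ such that
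\[
F=\{x=\infty\},\qquad S=\{y=\infty\},\qquad C_1=\{x=0\},
\]
and such that the frame is $(\del_x,\del_{1/y})$. Then $x$ is unique, and $y$ is unique up to an additive constant. A choice of $y$ is a \emph{normalization} of the pair.

The fibers of each $X_l$ are trees with normal crossings. So a contracted curve either lies in the image of $D$ or meets it at most once, transversally. It follows that the images of $D$ are chains, and that each blowup is of one of four types.
\begin{enumerate}
\item[(i)] The center is a node of the chain, and the exceptional curve is some $C_i$.
\item[(ii)] The center is a smooth point of the last component, and the exceptional curve is some $C_i$.
\item[(iii)] The center is a smooth point of the chain lying on $C_i$, and the exceptional curve is not in $D$. We call this curve a \emph{feather}.
\item[(iv)] The center is not on the chain.
\end{enumerate}
Denote the exceptional classes by $g_i$ in cases (i) and (ii), by $e_\al$ with $\al\in P_i$ in case (iii), and by $f_1,\ldots,f_r$ in case (iv). We have $g_i\cdot C_i=-1$. The class $e_\al$ has intersection $1$ with $C_i$ and $0$ with the other components, and the $f_l$ are orthogonal to $D$. So these three sets of classes do not depend on the ordering, and are locally constant in families.

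The blowups of types (i) and (ii) alone produce a fiber with self--intersections $-n_i$, where $n_i=b_i-|P_i|$. They are strict blowups of $(0)$, so $\n\in\bZ_{p,q}$. The multiplicities of this fiber satisfy~\eqref{e:mult}. Type (ii) creates a component of multiplicity one, while type (i) adds two multiplicities. Thus type (ii) creates the outer components. An inner component is created at the intersection of the nearest components of smaller multiplicity on its two sides. The pattern of these blowups therefore depends only on $\n$.

The kernel of $H^2(X;\R)\to H^2(X\setminus D;\R)$ is spanned by the duals of the components of $D$. So $\eta$ has an extension $\tilde\eta$ vanishing on $F$, $S$ and all the $g_i$. It is unique up to multiples of the dual of
\[
\sum m_iC_i-F=-\sum m_\al e_\al .
\]
Hence $\eta$ determines, and is determined by, the weights $w_\al=\tilde\eta(e_\al)$ modulo $\R(m_\al)$ together with the numbers $c_l=\eta(f_l)$. The $c_l$ are positive, since $f_l$ is effective and orthogonal to $D$.

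\begin{defi}\label{d:model}
Given $(\n,w,\bc)$, order each $P_i$ by non--increasing weight. For $(t,v)\in\UU_0$, blow up $\CP^1\times\CP^1$ as follows, starting from the chart $(x_1,y_1)=(x,y)$.

Suppose that $i$ is outer and that $C_i=\{x_i=0\}$ in a chart $(x_i,y_i)\in\C^2$. Blow up in order the points $y_i=t_\al$, $\al\in P_i$, of the successive proper transforms of $C_i$. If $i<k$, then blow up the point $y_i=v_i$ of $C_i$. This creates the next outer component $C_{i'}$, with the chart given by
\begin{equation}\label{e:chart}
x_i=x_{i'}\prod_{\al\in P_i}(y_i-t_\al),\qquad y_i=v_i+x_{i'}y_{i'}.
\end{equation}
Next perform the blowups of type (i). Those between $C_i$ and $C_{i'}$ are toric in the coordinates $(y_i-v_i,1/y_{i'})$. So a fixed Laurent monomial identifies each inner $C_l$, minus its nodes, with $\C^*$. Blow up in order its points $t_\al$, $\al\in P_l$. Finally, blow up $r$ successive points outside $D$.

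Let $\UU_r$ be the parameter space of this construction; thus $\UU_{l+1}$ is the total space of the family of surfaces $X\setminus D$ over $\UU_l$. Let $\UU\subset\UU_r$ be the set where the class $\eta$ given by $(w,\bc)$ is positive on every compact curve in $X\setminus D$. We set
\[
\MM(\n,w,\bc)=\UU/\fS_{w,\bc}.
\]
Here $\fS_{w,\bc}$ is the group of permutations of the $e_\al$ and of the $f_l$ which preserve the sets $P_i$ and the values of $w$ and $\bc$. It acts by relabeling, as explained in the proof of Proposition~\ref{p:moduli}.
\end{defi}

For a pair $\al\in P_i$, $\be\in P_{i'}$ of kind (A) or (B), with $\al$ blown up first, put
\begin{equation}\label{e:gamma}
\gamma_{\al\be}=e_\al-e_\be-\sum_{i<l\leq i',\ l\text{ outer}}g_l .
\end{equation}
Then $\eta(\gamma_{\al\be})=w_\al-w_\be$.

\begin{lem}\label{l:curves}
The set $\UU$ is nonempty and connected. For $r=0$ it is the complement in $\UU_0$ of the subspaces removed in the definition of $\MM(\n,w)$.
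\end{lem}

\begin{proof}
Let $r=0$. A compact curve in $X\setminus D$ is contracted in $X_0$, so it is the proper transform of a feather. A feather stays attached to $D$ until its point of attachment is blown up. A blowup of type (iii) at that point detaches it, and one of type (ii) moves it to the next outer component. By~\eqref{e:chart}, a feather attached at $y_i=v_i$ is moved to the point $y_{i'}=0$. So every compact curve has class $\gamma_{\al\be}$ for some pair with $(t,v)\in\Delta_{\al\be}$.

Conversely, let $(t,v)\in\Delta_{\al\be}$. Follow the feather $\al$ until it is detached by a feather $\delta$. If $\delta\neq\be$, then $(t,v)\in\Delta_{\delta\be}$, and we continue with $\delta$. Since $\gamma_{\al\delta}+\gamma_{\delta\be}=\gamma_{\al\be}$, the class $\gamma_{\al\be}$ is a sum of classes of compact curves. Therefore $\UU$ is the complement of the $\Delta_{\al\be}$ with $w_\al\leq w_\be$. For kind (A) our ordering makes this inequality an equality.

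For any $r$, the variety $\UU_r$ is smooth and connected. An effective class orthogonal to $D$ is orthogonal to $A$, so its components lie in $X\setminus D$. Hence $\UU_r\setminus\UU$ is the locus where one of finitely many classes~\eqref{e:leading}, orthogonal to $D$ and with $\eta\leq0$, is effective. By semicontinuity this locus is Zariski closed. At a general point the only compact curves in $X\setminus D$ are the $r$ last exceptional curves. So $\UU$ is a nonempty Zariski open set.
\end{proof}

\begin{prop}\label{p:moduli}
Smooth families of normalized complex pairs correspond, up to unique isomorphism, to smooth maps into $\bigsqcup\MM(\n,w,\bc)$. The union is over the triples of Theorem~\ref{t:main}(1).
\end{prop}

\begin{proof}
We first check that a point of $\UU$ gives a complex pair. The fibers of $X\to\CP^1$ contain finitely many classes of irreducible curves. For large $R$ the class $\tilde\eta+RA$ is positive on all of them: use $A$ for curves meeting $D$, and $\eta$ for the others. So this class is relatively ample, and adding a large multiple of $F$ makes it a K\"ahler class. Its restriction to $X\setminus D$ is $\eta$.

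Conversely, take a normalized complex pair with invariants $(\n,w,\bc)$, and label its classes $e_\al$ and $f_l$ compatibly with $w$ and $\bc$. We claim that the order of Definition~\ref{d:model} is good. The curves with class in $\Lambda$ are the proper transforms of the exceptional curves in any one presentation of $X$. There are three cases.
\begin{itemize}
\item The class of $C_i$, $i\geq2$, is $g_i$ minus the classes of the feathers and components created on $C_i$. These all come later.
\item The class of the proper transform of a feather $\al\in P_i$ is $e_\al$ minus some $g_l$ with $l>i$ outer, at most one $e_\be$, and some $f_l$. Here $\be$ belongs to $P_i$ or to a later outer index. If $\be\in P_i$, the curve is disjoint from $D$, and positivity of $\eta$ on it gives $w_\al>w_\be$.
\item In type (iv) the class is $f_l$ minus some $f_{l'}$, and positivity gives $c_l>c_{l'}$.
\end{itemize}
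This proves the claim.

So $X$ is an iterated blowup in that order. The center with class $e$ lies on $C_i$ exactly when $e\cdot C_i=1$. Hence the blowups are those of Definition~\ref{d:model}, for a unique point of $\UU$. In a family, the blowdowns are smooth by Step 2 and Lemma~\ref{l:blowdown}. The two rulings of $X_0$ vary smoothly by automatic transversality, and so do $x$ and $y$. Therefore the point of $\UU$ varies smoothly.

The compatible labelings form a torsor under $\fS_{w,\bc}$, and this defines its action on $\UU$. An automorphism of a normalized pair preserves $x$ and $y$, so it is the identity. Thus the action is free, and the statement follows. For $r=0$ the action permutes the $t_\al$, because~\eqref{e:chart} is symmetric in them.
\end{proof}

\section{The proofs of Theorems~\ref{t:main} and~\ref{t:versal}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A normalization is a section of a bundle of affine lines, so forgetting it is a weak equivalence. Equation~\eqref{e:F}, Theorems~\ref{t:compact} and~\ref{t:integrable}, and Proposition~\ref{p:moduli} give
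\[
\bigsqcup_{[W]}B\Symp_c(W)\simeq\bigsqcup\MM(\n,w,\bc).
\]
By Lemma~\ref{l:curves}, each space on the right is nonempty and connected. Taking $\pi_0$ gives the bijection in (1), and comparing components gives (3). The same lemma identifies the spaces with $r=0$, which gives (2).

For the diffeomorphism type, take a general point of $\UU$. After the blowups of types (i) and (ii) alone, the complement of $D$ is $\C^*\times\C$, the interior of $S^1\times D^3$. A feather on $C_i$ adds a two--handle along a $(-1)$--framed meridian of $C_i$, and is the cocore of that handle. A blowup of type (iv) adds a summand $\overline{\CP}^2$. As in \cite[\S4]{Li}, the result is the interior of $W_{p,q}(\n)\#r\overline{\CP}^2$. The statement about $[\om]=\eta$ is the definition of $w$ and $\bc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:versal}]
Grade the coordinate ring $\RR$ of $V$ by $\deg z_1^az_2^b=(a+qb)/p$. It has no derivations of negative degree. The torus weights of the tangent space $T^1$ are negatives of weights of nonconstant monomials~\cite{Ch,St}. So the whole miniversal deformation has negative weight. We take its base to be the corresponding affine cone, which does not change the homotopy type of $\Def^\circ(V)$.

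We use the theorem of Pinkham and Looijenga (\cite{Pi}, \cite[Appendix]{Lo}). It says that this base is a fine moduli space for projective schemes $Z$ with an ample reduced Weil divisor $Z_\infty$ and a \emph{polarization}, that is, a graded isomorphism
\[
\RR_Z/t\RR_Z\cong\RR,\qquad\RR_Z=\bigoplus_{l\geq0}H^0(Z,\OO(lZ_\infty)).
\]
Here $t$ is the section $1$ in degree one. The fiber of the deformation is $Z\setminus Z_\infty$, and the universal family is locally trivial along $Z_\infty$.

For $V$ itself, $Z$ is the toric surface with rays $(1,0)$, $(0,1)$ and $u_0-u_1$. It is obtained from $\overline V$ by blowing up $F\cap S$ and contracting the proper transform of $D$. The new exceptional curve becomes $Z_\infty$, and the contracted curves give two marked points on it.

Apply the same operations to a complex pair with $\eta=0$. There are no compact curves in $X\setminus D$, so $Z_\infty$ is ample. We contract the same chains as in the toric case, so $(Z,Z_\infty)$ is locally isomorphic to the toric pair along $Z_\infty$. Hence $\OO(lZ_\infty)/\OO((l-1)Z_\infty)$ is a line bundle of degree $\lfloor lp/q\rfloor$ on $Z_\infty\cong\CP^1$. Induction from $H^1(Z,\OO)=0$ gives $H^1(Z,\OO(lZ_\infty))=0$ for $l\geq0$. Therefore $\RR_Z/t\RR_Z$ is the ring of sections of the powers of the orbifold normal bundle of $Z_\infty$. Polarizations respecting the marked points are thus isomorphisms of $Z_\infty$, with its marked points and normal bundle, with the toric model. By propagation along the chain, as in Lemma~\ref{l:cap}, these correspond bijectively to frames.

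Conversely, a polarization determines two marked points on $Z_\infty$. The operations are undone by taking the minimal resolution, blowing up the points of the proper transform of $Z_\infty$ over the marked points, repeatedly if necessary, and contracting $Z_\infty$. If $Z\setminus Z_\infty$ is smooth, this gives a complex pair with $\eta=0$.

Both constructions work in families, by the vanishing of $H^1$ and by local triviality along $Z_\infty$. So $\Def^\circ(V)$ is a fine moduli space for complex pairs with $\eta=0$. The space $\bigsqcup_\n\MM(\n,0)$ is then the bundle of normalizations over it, with fiber $\C$. Now apply Theorem~\ref{t:main}(2).
\end{proof}

\section{Virtually overtwisted structures}\label{s:vot}

In this section we prove Theorem~\ref{t:vot}. Fix $1<j<k$, and change $D$ by letting $S$ meet $C_j$ in place of $C_1$. A frame is now a single nonzero vector tangent to $S$ at $S\cap C_j$. For a related realization of virtually overtwisted structures at infinity of affine surfaces, see Ghaed Sharaf and S\"uss~\cite{GS}.

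\emph{The spaces $\MM$.} Let $\n\in\bZ_{p,q}$ have $m_j=1$. The outer indices form two strings starting at $j$, one increasing and one decreasing. Give each string its own parameters $v$ and its own subspaces of kind (B), defined as in Section~\ref{s:intro} with the string in place of the list of all outer indices. Freeze the first parameter $v$ to be $1$ for the increasing string and $0$ for the decreasing one. In Definition~\ref{d:model}, start from $C_j=\{x=0\}$, blow up its feathers, and then proceed along both strings. The rest of the definition of $\MM$ is unchanged.

\emph{The model at infinity.} Let $(X^0,D)$ be given by this construction, with $\n=(1,2,\ldots,2,1)$, $r=0$ and general parameters. Let $A$ be supported on $D$, with positive coefficients decreasing rapidly with the distance from $S$. It has positive degree on each component of $D$, and $X^0\setminus D$ contains no compact curve. So $A$ is ample, and we define $\psi$ as before. Since $D$ has normal crossings, $\psi$ has no critical points near $D$. The Liouville field of $d^ce^\psi$ is $\nabla\psi/(1+|\nabla\psi|^2)$, in the metric given by $dd^c\psi$. The derivative of $\psi$ along it is less than $1$, so it is complete. Hence the end of $(X^0\setminus D,dd^ce^\psi)$ is the positive end of the symplectization of a tight contact structure $\xi$.

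\emph{The structure $\xi$ is $\xi_j$.} Sliding $C_j$ over $F$ unlinks it from $S$ and preserves the meridians of the $C_i$. So the handle description in Section~\ref{s:proofs} is unchanged, and $X^0\setminus D$ is the interior of $W_{p,q}(1,2,\ldots,2,1)$. List its two--handles as $\al_0,\ldots,\al_h$, with indices $i_0\leq\cdots\leq i_h$. Riemenschneider's point rule~\cite{Ri} gives $i_l-i_{l-1}=a_l-2$. Replace the handles by the differences of consecutive ones, by handle slides, and cancel the one--handle. This gives the linear plumbing with weights $-a_l$. Its spheres have classes
\[
\varepsilon_{l-1}-\varepsilon_l,\qquad\varepsilon_l=e_{\al_l}+\sum g_i,
\]
where the sum runs over the $i\neq j$ from $j$ to $i_l$. The value of $c_1$ on the $l$--th sphere is $|i_{l-1}-j|-|i_l-j|$. This is the $l$--th rotation number of the Legendrian chain defining $\xi_j$. The plumbing is simply connected, so $\xi$ and $\xi_j$ induce the same Spin$^c$ structure. By the classification of tight structures on lens spaces~\cite{Gi,Ho}, they are isotopic.

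\begin{proof}[Proof of Theorem~\ref{t:vot}]
Use $X^0$ in place of $\overline V$. Lemma~\ref{l:taming} holds with $\varphi=\psi$. In Lemma~\ref{l:cap}, mark a point on each of the three end components, and start from $C_j$. Its three nodes determine the isomorphism of this sphere with the model, and the frame determines the isomorphism of its normal bundle. Then propagate along the three branches. Section~\ref{s:integrable} uses only the spheres $F$ and $S$, the divisor $A$, and the fact that the rest of $D$ lies in a fiber. So it applies unchanged.

In Section~\ref{s:complex}, the component $C_j$ is now the proper transform of $\{x=0\}$, and blowups of type (ii) occur at both ends of the chain of the $C_i$. The tuples $\n$ which arise are those whose fiber can be contracted to $C_j$, namely those with $m_j=1$. The first centers of type (ii) on the two sides are distinct points of $C_j$. Placing them at $y=0$ and $y=1$ fixes $y$, and the frame fixes $x$, so no normalization is needed. A feather can only move away from $C_j$, along one of the two strings. The proofs of Lemma~\ref{l:curves} and Proposition~\ref{p:moduli} therefore apply to each string, and we conclude as in Section~\ref{s:proofs}.

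On $L(p,1)$ every virtually overtwisted structure is some $\xi_j$. All the $b_i$ equal $2$, so~\eqref{e:mult} and $m_j=1$ force $\n=(1,2,\ldots,2,1)$. The two feathers lie on different strings, so no subspace is removed. Hence $\MM(\n,w)$ is an affine space for every $w$.
\end{proof}

\end{document}
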